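\documentclass[conference]{IEEEtran}
\usepackage{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\defeq}{\triangleq}
\newcommand{\pguess}{p_{\operatorname{guess}}}
\newcommand{\set}[1]{\mathsf{#1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\kett}[1]{|#1\rangle\!\rangle}
\newcommand{\bbra}[1]{\langle\!\langle#1|}
\newcommand{\SZK}{\mathsf{SZK}}
\newcommand{\QSZK}{\mathsf{QSZK}}
\newcommand{\QIP}{\mathsf{QIP}}
\newcommand{\SD}{\mathrm{SD}}
\newcommand{\QSD}{\mathrm{QSD}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Polarization of the Trace Distance\\ at Every Inverse-Polynomial Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
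\maketitle

\begin{abstract}
We prove that deciding whether two efficiently preparable quantum states have trace distance at least $\alpha$ or at most $\beta$ admits a quantum statistical zero-knowledge proof whenever $\alpha-\beta\ge1/\poly(n)$, and likewise for the fidelity. For general thresholds on the trace distance, the best previous result required a gap $\Omega(1/\log n)$. We also prove that this logarithmic gap cannot be improved by classical black-box reductions: relative to an oracle, the classical problem with gap $o(1/\log n)$ has no classical statistical zero-knowledge proof.
\end{abstract}
\bigskip

A \textit{polarization procedure} turns a small difference in the quality of two channels into an overwhelming one. Suppose that a uniform bit $U$ is sent through a channel $u\mapsto\rho_u$. The receiver can guess it with probability
\begin{equation}\label{eq:helstrom}
\pguess=\tfrac12(1+T),\qquad T\defeq\tfrac12\|\rho_0-\rho_1\|_1 .
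\end{equation}
We are handed a circuit for the channel, and promised that either $T\ge\alpha$ or $T\le\beta$. Without knowing which, we must build a new channel that is almost noiseless in the first case and almost useless in the second.

Entropies are easy to amplify, because they add up under tensor products. Guessing probabilities, however, do not rank channels as entropies do. If $\alpha^2\le\beta<\alpha$, the erasure channel with $T=\beta$ is \textit{less noisy}~\cite{KM} than the binary symmetric channel with $T=\alpha$: it conveys at least as much Shannon information under every encoding~\cite{Nair}. The direct comparison of entropies then points the wrong way. Is there nevertheless a way to express~(\ref{eq:helstrom}) through entropies, and thus to polarize, at a cost polynomial in $1/(\alpha-\beta)$?

\bigskip\section{Polarization of binary channels}

The question comes from the theory of statistical zero-knowledge proofs. The problems that have such proofs form the class $\SZK$, or $\QSZK$ if the parties are quantum. Sahai and Vadhan~\cite{SV} and Watrous~\cite{Wat02,Wat09} characterized these classes by the following problems.

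\begin{definition}[\cite{SV,Wat02}]
Let $\alpha>\beta$ be polynomial-time computable functions of the input size $n$.
\begin{enumerate}[label=\roman*)]
\item In \emph{Quantum State Distinguishability}, $\QSD[\alpha,\beta]$, the input is a pair of quantum circuits preparing mixed states $\rho_0,\rho_1$. One must accept if $T\ge\alpha$ and reject if $T\le\beta$.
\item \emph{Statistical Difference}, $\SD[\alpha,\beta]$, is the same problem for two distributions sampled by classical circuits.
\end{enumerate}
\end{definition}

The original polarization lemmas place these problems in $\QSZK$ and $\SZK$ for constants with $\alpha^2>\beta$. Holenstein and Renner~\cite{HR} showed that this condition is necessary for a restricted family of procedures, called oblivious. The range was extended to $\alpha^2-\beta\ge1/\poly(n)$ in~\cite{BDRV}, with quantum versions in~\cite{Liu,HL}. Very recently, Hu and Liu~\cite{HL} removed the square. They approximate $T$ within $\varepsilon$ by a \textit{signed} combination of entropies of mixtures of $\rho_0$ and $\rho_1$. Their coefficients are bounded by $2^{O(1/\varepsilon)}$, which gives both containments when $\alpha-\beta=\Omega(1/\log n)$.

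What remains is the case of a general inverse-polynomial gap. As Liu~\cite{Liu} points out, $\QSD$ was then known only to have a two-message quantum interactive proof, and it could conceivably have been complete for the corresponding class $\QIP(2)$. We settle this case.

A related result is Buscemi's reverse data-processing theorem~\cite{Bus}, according to which guessing probabilities characterize degradability, although Shannon entropies do not. Its proof uses the separation theorem to obtain a signed linear witness. It then makes the witness physical, by shifting it by a multiple of the identity, rescaling it, and moving it across a maximally entangled state. Both steps have loose analogues in our proofs. Operations of the second kind, applied to the amplitudes of a purification, turn the signed operator $\rho_0-\rho_1$ into states whose entropies reveal its trace norm. The separation theorem provides channels that differ in guessing probability, but that no efficient classical comparison of entropies can tell apart.

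\bigskip\section{Quantum states and entropic tests}

A circuit prepares a mixed state of a system $S$ by preparing a pure state of $SE$ from $\ket{0\cdots0}$ and discarding $E$. Gates are taken from a fixed standard universal set, and the size of a circuit is at least its number of qubits. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $F\defeq\|\sqrt{\rho_0}\sqrt{\rho_1}\|_1$ for the fidelity. For $W\ge0$, normalized or not, we put $h(W)\defeq-\Tr W\ln W$. The entropy of a state in bits is $H\defeq h/\ln2$.

To a matrix $K$ we associate the vector $\kett{K}\defeq\sum_{ij}K_{ij}\ket i\ket j$, of norm $\|K\|_2$. Thus $\kett{I_d}=\sqrt d\,\ket{\Phi^+_d}$, where $\ket{\Phi_d^+}$ is maximally entangled, and
\begin{equation}\label{eq:vec}
(G\otimes G')\kett K=\kett{GKG'^\top},\quad \Tr_2\kett K\bbra{K'}=KK'^\dagger .
\end{equation}
A circuit for $\kett K$ yields one for $\kett{K^\dagger}$: conjugate every gate and exchange the two registers.

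\begin{definition}[Entropic test]\label{def:test}
An \emph{entropic test} for a promise problem assigns to each instance two states $\omega,\omega'$ such that $H(\omega)-H(\omega')\ge1$ on instances to be accepted, and $H(\omega)-H(\omega')\le-1$ on instances to be rejected. The test is \emph{efficient} if circuits for $\omega,\omega'$ can be written down in polynomial time. It is \emph{classical} if these are classical sampling circuits.
\end{definition}

We need the following known facts.
\begin{enumerate}[label=(\alph*)]
\item A problem with an efficient entropic test is in $\QSZK$~\cite{BST}.
\item A problem is in $\QSZK$ if and only if it reduces in polynomial time to $\QSD[0.9,0.1]$. These thresholds can be improved to $1-2^{-k}$ and $2^{-k}$ in time $\poly(n,k)$~\cite{Wat02,Wat09}.
\item Every problem in $\SZK$ has an efficient classical entropic test~\cite{GV}. The construction uses the verifier and the simulator only as subroutines. It therefore holds relative to any oracle, the two samplers being oracle circuits.
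\end{enumerate}

\bigskip\section{Main result: quantum and classical polarization}

With quantum circuits, the opening question has a positive answer.

\begin{theorem}\label{th:main}
There is a deterministic algorithm that takes $\varepsilon\in(0,1)$ and circuits of total size $n$ preparing unit vectors $\ket a_{SE},\ket b_{SE}$, runs in time $\poly(n,1/\varepsilon)$, and outputs circuits for states $\omega_j$ and rational numbers $c_j$ such that $\sum_{j\ge0}|c_j|\le\poly(n,1/\varepsilon)$ and
\begin{equation}\label{eq:main}
\Big|\,\big\|\Tr_E\ket a\bra b\big\|_1-c_0-\sum_{j\ge1}c_jH(\omega_j)\Big|\le\varepsilon .
\end{equation}
Consequently, whenever $\alpha-\beta\ge1/\poly(n)$, the following hold.
\begin{enumerate}[label=\roman*)]
\item $\QSD[\alpha,\beta]$ is in $\QSZK$.
\item An instance of $\QSD[\alpha,\beta]$ can be converted, in time $\poly(n,k)$, into an instance of $\QSD[1-2^{-k},2^{-k}]$ with the same answer.
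\item Deciding whether $F\ge\alpha$ or $F\le\beta$ is in $\QSZK$.
\end{enumerate}
\end{theorem}

The idea of aiming for a signed combination of entropies is due to Hu and Liu~\cite{HL}. What is new in~(\ref{eq:main}) is that its cost is polynomial, rather than exponential, in $1/\varepsilon$. This requires different states. Ours are obtained by superposing a compressed purification, a compressed conjugate purification, and a maximally entangled state.

The construction uses interference even when $\rho_0$ and $\rho_1$ are classical, and the next theorem shows that it has no classical substitute. Let $N=2^n$, and let $f:[N^2]\to[N]\times\{0,1\}$ be a function, written $f(x)=(y_x,b_x)$. It defines the classical channel
\begin{equation}\label{eq:wf}
u\longmapsto(y_x,\,b_x\oplus u),\qquad x\text{ uniformly random}.
\end{equation}
Denote by $T_f$ the distance between its two output distributions. A \textit{sampler of cost $C$} is a classical algorithm $\cS$ that uses at most $C$ random bits and at most $C$ adaptive queries to $f$, and is otherwise unrestricted. Its output distribution is $\cS^f$.

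\begin{theorem}\label{th:classical}
There is a constant $c>0$ with the following property. Let $1/n\le\varepsilon\le c$. If two samplers of cost $C$ form an entropic test for deciding whether $T_f\ge\frac12+\varepsilon$ or $T_f\le\frac12-\varepsilon$, then
\[
C\ge c\,2^{c/\varepsilon}.
\]
Consequently, for every positive $\varepsilon(n)=o(1/\log n)$, there is an oracle relative to which $\SD[\frac12+\varepsilon,\frac12-\varepsilon]$ is not in $\SZK$.
\end{theorem}

The classical test of~\cite{HL} treats the channel as a black box, so the exponent $1/\varepsilon$ and the threshold $1/\log n$ are both of the right order. The barrier of~\cite{HR} concerns only oblivious procedures and was bypassed in~\cite{HL}, whereas Theorem~\ref{th:classical} allows any classical use of the black box. For the same channels~(\ref{eq:wf}), with $f$ queried in superposition, the proof of Theorem~\ref{th:main} gives a test of cost $\poly(n,1/\varepsilon)$.

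We record two applications. Let $\QIP_{\rm bit}$ be the class of problems with a two-message quantum interactive proof in which the prover answers with one bit, and completeness exceeds soundness by $1/\poly(n)$. This class contains $\QSZK$, and $\QSD$ with inverse-polynomial gap is complete for it~\cite{HL}. Part~(\textit{i}) of Theorem~\ref{th:main} thus gives:

\begin{corollary}\label{cor:bit}
$\QIP_{\rm bit}=\QSZK$.
\end{corollary}

The second application returns to the comparison of channels. For classical channels $w:\{0,1\}\to\set Y$ and $w':\{0,1\}\to\set Z$, the failure of $w$ to be degradable to $w'$ is measured by the deficiency
\[
\Delta(w,w')\defeq\min_{\varphi}\max_u\tfrac12\|(\varphi\circ w)(\cdot|u)-w'(\cdot|u)\|_1 ,
\]
where $\varphi$ ranges over all channels from $\set Y$ to $\set Z$.

\begin{corollary}[Degradability]\label{cor:deg}
For binary-input classical channels given by sampling circuits, deciding whether $\Delta(w,w')\ge\alpha$ or $\Delta(w,w')\le\beta$ is in $\QSZK$ whenever $\alpha-\beta\ge1/\poly(n)$.
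\end{corollary}

\section{Proof of Theorem~\ref{th:main}}

Write $\ket a=\kett A$ and $\ket b=\kett B$. By~(\ref{eq:vec}), the quantity to be approximated is $\|X\|_1$, where
\[
X\defeq AB^\dagger,\qquad\|X\|_1\le\|A\|_2\|B\|_2=1 .
\]
We split $\|X\|_1$ into log-determinants, one for each scale of singular values. At each scale we compress $A$ and $B$ to a matching dimension. After compression, the identity matrices needed to turn the determinant into an entropy have only polynomial weight.

\medskip\noindent\textit{Step 1: separating the scales.}
For $s>0$ and a matrix $X$ with singular values $x_i$, let
\[
\ell_s(X)\defeq s\ln\det\Big(I+\frac{X^\dagger X}{s^2}\Big)=\sum_is\ln\Big(1+\frac{x_i^2}{s^2}\Big).
\]
The functions $\ln(1+y^2)$ and $\sqrt{\ln(1+y^2)}$ are $1$-Lipschitz on $y\ge0$; for the second, use $\ln(1+y^2)\ge y^2/(1+y^2)$. Mirsky's inequality~\cite{Mirsky} bounds the $p$-norm distance between the ordered singular values of $X$ and $X'$ by $\|X-X'\|_p$. Hence
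\begin{align}
|\ell_s(X)-\ell_s(X')|&\le\|X-X'\|_1,\label{eq:lip1}\\
\big|\sqrt{\ell_s(X)}-\sqrt{\ell_s(X')}\big|&\le\|X-X'\|_2/\sqrt s .\label{eq:lip2}
\end{align}
In particular, $\ell_s(X)\le1$ for our $X$.

Since $\int_0^\infty\ln(1+x^2/s^2)\,ds=\pi x$, we have the Coulson-type formula~\cite{Coulson}
\[
\pi\|X\|_1=\int_0^\infty\ell_s(X)\,\frac{ds}s .
\]
Fix a power of two $\eta\in(\varepsilon/16,\varepsilon/8]$, and let $s_i=(1+\eta)^i$ for $i\in\mathbb Z$. As $\ell_s(X)/s$ decreases with $s$, comparison with Riemann sums gives
\[
\pi\|X\|_1\le\eta\sum_{i\in\mathbb Z}\ell_{s_i}(X)\le(1+\eta)\pi\|X\|_1 .
\]
Let $\set G$ be the set of those $s_i$ that lie in $[\eta^22^{-n},1/\eta]$, so that $|\set G|=\poly(n,1/\varepsilon)$. Because $\ell_s(X)\le1/s$, the terms $\ell_{s_i}(X)$ above this range add up to at most $2$. Because $\ln(1+y^2)\le2\sqrt y$ and $X$ has rank at most $2^n$, we also have $\ell_s(X)\le2\sqrt{2^ns}$. The terms below the range therefore add up to at most $2\eta/(1-(1+\eta)^{-1/2})\le8$. It follows that
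\begin{equation}\label{eq:grid}
\Big|\,\|X\|_1-\frac\eta\pi\sum_{s\in\set G}\ell_s(X)\Big|\le4\eta .
\end{equation}

\medskip\noindent\textit{Step 2: a coherent compression.}
We use a version of the CountSketch matrix~\cite{CCF}, whose ability to approximate matrix products is well known~\cite{CW}. Consider a register with basis $\ket x$, $x\in\mathbb F_2^\nu$, and let $d$ be any power of two. A seed $r=(L,q,z)$, uniform in a set $\set R$, consists of a binary $(\log_2d)\times\nu$ matrix $L$, a quadratic form $q(x)=\sum_{i<j}q_{ij}x_ix_j$, and a vector $z\in\mathbb F_2^\nu$. It defines the real $d\times2^\nu$ matrix
\[
\Gamma_r\ket x\defeq\xi(x)\ket{Lx},\qquad\xi(x)\defeq(-1)^{q(x)+z\cdot x}.
\]
Averaging over $z$ shows that $\E\,\Gamma_r^\top\Gamma_r=I$. The map
\begin{equation}\label{eq:iso}
\ket v\longmapsto|\set R|^{-1/2}\sum_r\ket r\otimes\Gamma_r\ket v
\end{equation}
is thus an isometry. It has a circuit of size $\poly(\nu,\log d)$ that leaves no garbage. One prepares $L$ and $q$ in uniform superposition, applies the phase $(-1)^{q(x)}$, and computes $Lx$ into a new register. Hadamard gates then turn the register holding $x$ into the register holding $z$.

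For any matrices $K,K'$ with $2^\nu$ columns,
\begin{equation}\label{eq:sketch}
\E\,\big\|K(\Gamma_r^\top\Gamma_r-I)K'^\dagger\big\|_2^2\le\frac2d\,\|K\|_2^2\,\|K'\|_2^2 .
\end{equation}
To see this, denote the columns by $k_x,k'_x$. The matrix on the left is the following sum over unordered pairs of distinct points:
\[
\sum_{\{x,x'\}}\xi(x)\xi(x')\,\mathbf 1[Lx=Lx']\,\big(k_xk_{x'}'^{\dagger}+k_{x'}k_x'^{\dagger}\big).
\]
The signs attached to two different pairs are uncorrelated. Indeed, if the four points have nonzero sum, the average over $z$ vanishes. Otherwise they form an affine plane, and some product of two affine functions is nonzero at exactly one of them. The sum of $q(x)+z\cdot x$ over the plane is then a nonzero linear function of $(q,z)$, so the average vanishes again. Since $L$ is independent of the signs and $\Pr[Lx=Lx']=1/d$, Eq.~(\ref{eq:sketch}) follows.

\medskip\noindent\textit{Step 3: compressing both systems.}
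Let $\delta$ be the largest power of two not exceeding $\min\{\eta,1/|\set G|\}$, and fix $s\in\set G$. Choose a power of two $d$, and then $d'$ and $\lambda$, such that
\begin{equation}\label{eq:param}
\delta^{-2}\le sd<2\delta^{-2},\qquad d'=d/\delta^4,\qquad\lambda=\delta^2/d .
\end{equation}
Here $d\ge2$ because $s\le1/\delta$, and $\log d'=O(n+\log(1/\varepsilon))$. Let $\Gamma$ compress $E$ to dimension $d$, and let $\Gamma'$, independently, compress $S$ to dimension $d'$. From now on, $r\in\set R$ denotes the pair of their seeds.

First put $\tilde A=A\Gamma^\top$, $\tilde B=B\Gamma^\top$ and $\tilde X=\tilde A\tilde B^\dagger$. By~(\ref{eq:lip2}) and~(\ref{eq:sketch}), the difference $e=|\ell_s(\tilde X)^{1/2}-\ell_s(X)^{1/2}|$ satisfies $\E\,e^2\le2/(sd)\le2\delta^2$. As $\ell_s(X)\le1$,
\begin{equation}\label{eq:inner}
\E\,|\ell_s(\tilde X)-\ell_s(X)|\le\E\,(2e+e^2)\le4\delta .
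\end{equation}
The $d\times d$ matrices $P=\tilde A^\dagger\tilde A$ and $Q=\tilde B^\dagger\tilde B$ have expected trace one. By the polar decomposition, $\tilde X$ has the same nonzero singular values as $\sqrt P\sqrt Q$.

Next put $A_r=\Gamma'\tilde A$ and $B_r=\Gamma'\tilde B$, both of size $d'\times d$, and
\[
P_r\defeq A_r^\dagger A_r+\lambda I_d,\qquad Q_r\defeq B_r^\dagger B_r+\lambda I_d .
\]
For fixed $\Gamma$, apply~(\ref{eq:sketch}) to $\Gamma'$ with $K=K'=\tilde A^\dagger$. Since $\|\cdot\|_1\le\sqrt d\,\|\cdot\|_2$ on $d\times d$ matrices, we get
\[
\E\,\|P_r-P\|_1\le\sqrt{2d/d'}\;\E\Tr P+\lambda d\le3\delta^2 ,
\]
and the same bound holds for $Q_r-Q$. The Powers--St{\o}rmer inequality~\cite{PS} states that $\|\sqrt{P_r}-\sqrt P\|_2^2\le\|P_r-P\|_1$. Combining it with Cauchy--Schwarz and $\E\Tr Q_r=1+\delta^2$ gives
\begin{align*}
&\E\,\|\sqrt{P_r}\sqrt{Q_r}-\sqrt P\sqrt Q\|_1\\
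&\quad\le\E\,\|\sqrt{P_r}-\sqrt P\|_2\|\sqrt{Q_r}\|_2\\
&\qquad+\E\,\|\sqrt P\|_2\|\sqrt{Q_r}-\sqrt Q\|_2\\
&\quad\le\sqrt3\,\delta\,\big(\sqrt{1+\delta^2}+1\big)\le4\delta .
\end{align*}
By~(\ref{eq:lip1}) and~(\ref{eq:inner}), therefore,
\begin{equation}\label{eq:compressed}
\big|\E\,\ell_s(\sqrt{P_r}\sqrt{Q_r})-\ell_s(X)\big|\le8\delta .
\end{equation}

\medskip\noindent\textit{Step 4: removing the product.}
We now replace the product of two matrices by a block matrix in which each occurs linearly. This device is familiar from random matrix theory~\cite{HT}. Let $m=d'+d$ and $\gamma=s/\sqrt\lambda$, and define the $m\times m$ matrices
\[
M_r\defeq\begin{pmatrix}0&A_r\\B_r^\dagger&\gamma I_d\end{pmatrix},\qquad W_r\defeq M_rM_r^\dagger .
\]
Then
\[
W_r+\lambda I=\begin{pmatrix}A_rA_r^\dagger+\lambda I&\gamma A_r\\\gamma A_r^\dagger&Q_r+\gamma^2I\end{pmatrix}.
\]
The upper left block has determinant $\lambda^{d'-d}\det P_r$. Since $A_r^\dagger(A_rA_r^\dagger+\lambda I)^{-1}A_r=I-\lambda P_r^{-1}$, its Schur complement is $Q_r+s^2P_r^{-1}$. Thus
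\[
\det(W_r+\lambda I)=\lambda^{d'-d}\det(P_rQ_r+s^2I),
\]
which we rewrite as
\begin{align}
\ell_s(\sqrt{P_r}\sqrt{Q_r})={}&s\ln\det(W_r+\lambda I)\nonumber\\
&-s(d'-d)\ln\lambda-2sd\ln s .\label{eq:schur}
\end{align}

A log-determinant is a derivative of an entropy:
\[
-\frac d{dt}\,h(W_r+tI)=\ln\det(W_r+tI)+m .
\]
As $t$ runs from $\lambda$ to $\lambda'\defeq\lambda+\tau$, the right-hand side changes by at most $m\tau/\lambda$. Taking $\tau=\delta\lambda/(sm)$, which is at most $\lambda$, we obtain
\begin{align}
\Big|\frac s\tau\big[h(W_r+\lambda I)&-h(W_r+\lambda'I)\big]\nonumber\\
&-sm-s\ln\det(W_r+\lambda I)\Big|\le\delta .\label{eq:diff}
\end{align}

\medskip\noindent\textit{Step 5: rescaling to physical states.}
We have $\E\Tr W_r=2+\gamma^2d$. For $t\in\{\lambda,\lambda'\}$, let $Z_t=2+\gamma^2d+tm$ and define the density operator
\[
\omega_{s,t}\defeq\frac1{Z_t|\set R|}\sum_r\ket r\bra r\otimes(W_r+tI).
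\]
Its block-diagonal form gives
\begin{equation}\label{eq:cq}
\E\,h(W_r+tI)=Z_t\big[h(\omega_{s,t})-\ln(Z_t|\set R|)\big].
\end{equation}

This state has a circuit of size $\poly(n,1/\varepsilon)$. Encode a row of $M_r$ by a flag qubit, naming its block, and an index of $\log_2d'$ qubits, padded with zeros where needed. Encode columns in the same way. With the two flags written first, the vector $|\set R|^{-1/2}\sum_r\ket r\kett{M_r}$ equals
\begin{align*}
&\ket{01}\,|\set R|^{-1/2}\sum_r\ket r\kett{A_r}+\ket{10}\,|\set R|^{-1/2}\sum_r\ket r\kett{B_r^\dagger}\\
&\quad+\gamma\sqrt d\;\ket{11}\,|\set R|^{-1/2}\sum_r\ket r\ket{\Phi_d^+}.
\end{align*}
By~(\ref{eq:vec}), and because $\Gamma,\Gamma'$ are real, the first two terms are obtained by applying the isometries~(\ref{eq:iso}) to both halves of $\kett A$ and of $\kett{B^\dagger}$. The third is elementary. We can therefore prepare the normalized vector by setting the flags with amplitudes proportional to $1,1,\gamma\sqrt d$ and running the three circuits under their control. Dephasing $r$ and discarding the column leaves the state proportional to $\sum_r\ket r\bra r\otimes W_r$. Replacing this state by $I/(m|\set R|)$ with probability $tm/Z_t$ gives $\omega_{s,t}$.

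Equations~(\ref{eq:compressed})--(\ref{eq:cq}) now show that $\ell_s(X)$ is within $9\delta$ of
\begin{equation}\label{eq:onescale}
\frac s\tau\big[Z_\lambda h(\omega_{s,\lambda})-Z_{\lambda'}h(\omega_{s,\lambda'})\big]-\zeta_s ,
\end{equation}
where
\begin{align*}
\zeta_s={}&\frac s\tau\big[Z_\lambda\ln(Z_\lambda|\set R|)-Z_{\lambda'}\ln(Z_{\lambda'}|\set R|)\big]\\
&+sm+s(d'-d)\ln\lambda+2sd\ln s .
\end{align*}
Although $d$ may be exponentially large, the choice~(\ref{eq:param}) ensures that
\begin{gather*}
sm\le4\delta^{-6},\qquad s/\lambda\le2\delta^{-4},\qquad s/\tau\le8\delta^{-11},\\
\gamma^2d\le4\delta^{-6},\qquad tm\le4\delta^{-2}.
\end{gather*}
The logarithms of $|\set R|$, $\lambda$ and $s$ are polynomially bounded too. Hence all coefficients in~(\ref{eq:onescale}) are at most $\poly(n,1/\varepsilon)$ in absolute value.

Substituting~(\ref{eq:onescale}) into~(\ref{eq:grid}) approximates $\|X\|_1$ within $4\eta+9\eta\delta|\set G|/\pi\le7\varepsilon/8$. It remains to round the coefficients and to compile the rotations and controlled gates into the fixed gate set. By the Solovay--Kitaev theorem and Fannes' inequality, this can be done in polynomial time with additional error at most $\varepsilon/8$. This proves~(\ref{eq:main}).

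\medskip\noindent\textit{Step 6: the consequences.}
Let $\ket{\psi_0}_{SE},\ket{\psi_1}_{SE}$ be the purifications prepared by the input circuits, with environments padded to equal size. Adjoin one qubit to $E$, and let $\ket a$ and $\ket b$ be the two vectors
\begin{equation}\label{eq:ab}
\sqrt p\,\ket{\psi_0}\ket0\pm\sqrt{1-p}\,\ket{\psi_1}\ket1 .
\end{equation}
Then $\Tr_E\ket a\bra b=p\rho_0-(1-p)\rho_1$, whose trace norm at $p=1/2$ is $T$. By Uhlmann's theorem, $F=\|\Tr_S\ket{\psi_0}\bra{\psi_1}\|_1$. So~(\ref{eq:main}) applies to both quantities.

Let $g=\alpha-\beta$ and $\varepsilon=g/4$. Subtract $(\alpha+\beta)/2$ from $c_0$, and let $\omega_0$ be a maximally mixed qubit. Then $\sum_{j\ge0}c_jH(\omega_j)$ is at least $g/4$ on instances to be accepted, and at most $-g/4$ on instances to be rejected. Let $n'$ be the total number of qubits of the $\omega_j$, and let $k_j$ be an integer nearest to $4(n'+1)c_j/g$. Rounding changes the rescaled sum by at most $n'$. Therefore
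\[
\omega=\bigotimes_{k_j>0}\omega_j^{\otimes k_j},\qquad\omega'=\bigotimes_{k_j<0}\omega_j^{\otimes|k_j|}
\]
is an efficient entropic test. Fact~(a) gives~(\textit{i}) and~(\textit{iii}), and fact~(b) then gives~(\textit{ii}).\hfill$\square$

\medskip\noindent\textit{Proof of Corollary~\ref{cor:deg}.}
For binary inputs, the equivalence between degradability and guessing has a quantitative form due to Torgersen~\cite{Torg}:
\[
\Delta(w,w')=\max_{0\le p\le1}\big[\pguess(U|Z)-\pguess(U|Y)\big],
\]
where the input $U$ has distribution $(p,1-p)$. The bracket is $2$-Lipschitz in $p$, so restricting $p$ to a grid of mesh $g/4$ lowers the maximum by at most $g/2$. Each guessing probability has the form $\frac12+\frac12\|p\rho_0-(1-p)\rho_1\|_1$. By~(\ref{eq:main}) and~(\ref{eq:ab}), Step~6 gives at each grid point an efficient entropic test for whether the bracket is at least $\alpha-g/2$ or at most $\beta$. Use facts~(a) and~(b) to turn each test into a pair of states with thresholds $1-2^{-k}$ and $2^{-k}$, and take the tensor product over the grid. The product pair is far apart if one factor is, and close if all factors are. For $k=O(\log(2/g))$ large enough, this is an instance of $\QSD[0.9,0.1]$.\hfill$\square$

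\section{Proof of Theorem~\ref{th:classical}}

We construct two random ensembles of functions $f$ that have different values of $T_f$, but on which every sampler of small cost has almost the same expected entropy.

\medskip\noindent\textit{Step 1: the two ensembles.}
We begin with a moment-matching argument, standard in statistical estimation~\cite{LNS,CL}. By Bernstein's theorem~\cite{Bern}, there is $\kappa>0$ such that, for all $k\ge1$, every polynomial of degree at most $k$ differs from $|t|$ by at least $\kappa/k$ somewhere on $[-1,1]$. Let $\set K$ be the convex hull of the curve $(t,t^2,\dots,t^k,|t|)$, $t\in[-1,1]$. The maximum of a linear functional $(e_1,\dots,e_k,e)$ on the compact convex set $\set K-\set K$ is the maximum minus the minimum of $e|t|+\sum_ie_it^i$. This is at least $2|e|\kappa/k$. The separation theorem therefore gives
\[
(0,\dots,0,2\kappa/k)\in\set K-\set K .
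\]
In other words, there are distributions $\mu_0,\mu_1$ on $[-1,1]$ with the same first $k$ moments, whose absolute means $m_i=\int|t|\,d\mu_i$ satisfy $m_1-m_0=2\kappa/k$. We take $k=\lfloor\kappa/(8\varepsilon)\rfloor$, which is positive if $c$ is small.

Define a distribution $\nu_i$ of $p\in[0,1]$ as follows. With probability $1/2$, set $p=1/2+t/4$ with $t\sim\mu_i$. Otherwise, set $p=0$ with probability $1-(m_0+m_1)/4$, and $p=1/2$ with the remaining probability. The mean of $|1-2p|$ is then $\frac12+\frac\kappa{4k}$ under $\nu_1$ and $\frac12-\frac\kappa{4k}$ under $\nu_0$, where $\frac\kappa{4k}\ge2\varepsilon$. The signed measure $\nu_1-\nu_0$ is supported on $[\frac14,\frac34]$, has total absolute mass at most one, and annihilates polynomials of degree at most $k$.

In ensemble $i$, first draw $p_1,\dots,p_N$ independently from $\nu_i$. Then, independently for each $x$, draw the label $y_x$ uniformly and set $b_x=1$ with probability $p_{y_x}$. We have
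\[
T_f=\sum_y|V_y|,\qquad V_y\defeq N^{-2}\sum_{x:\,y_x=y}(-1)^{b_x}.
\]
Given the $p_y$, the variable $V_y$ has mean $(1-2p_y)/N$ and variance at most $N^{-3}$. The average $N^{-1}\sum_y|1-2p_y|$ has variance at most $1/N$. Hence the expected distance of $T_f$ from $\frac12\pm\frac\kappa{4k}$ is at most $2/\sqrt N$. By Markov's inequality, each ensemble satisfies its side of the promise except with probability $2/(\varepsilon\sqrt N)$.

Suppose that $\cS,\cS'$ form an entropic test of cost $C\ge1$, and put $D(f)=H(\cS^f)-H(\cS'^f)$. Since $|D|\le C$, the expectations $\E_0,\E_1$ over the two ensembles satisfy
\begin{equation}\label{eq:must}
\E_1D-\E_0D\ge2-\frac{8C}{\varepsilon\sqrt N}.
\end{equation}
We will show, on the other hand, that every sampler of cost $C$ obeys
\begin{equation}\label{eq:claim}
\big|\E_1h(\cS^f)-\E_0h(\cS^f)\big|\le12\,C^22^{-k}+\frac{C^3}N .
\end{equation}
Since $N\ge2^{1/\varepsilon}$ and $k=\lfloor\kappa/(8\varepsilon)\rfloor$, these two inequalities force $C\ge c\,2^{c/\varepsilon}$ for a suitable absolute constant $c$.

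\medskip\noindent\textit{Step 2: changing one label at a time.}
Pass from one ensemble to the other by switching the distribution of $p_y$ from $\nu_0$ to $\nu_1$, for $y=1,\dots,N$ in turn. Fix $y$, and let $\Phi(p)$ be the expectation of $h(\cS^f)$ at this stage, conditional on $p_y=p$. It suffices to prove
\begin{equation}\label{eq:onestep}
\Big|\int\Phi\,d(\nu_1-\nu_0)\Big|\le\frac{12\,C^22^{-k}}N+\frac{C^3}{N^2}.
\end{equation}

Let $\set B=\{x:y_x=y\}$. Discard every run of the sampler that queries two distinct points of $\set B$, and let $\tilde\cS^f$ be the subnormalized output distribution of the remaining runs. Each new query has a uniform label, independently of the past. On average over $f$, a run therefore queries $\set B$ with probability at most $C/N$, and is discarded with probability at most $C^2/N^2$. All entries of $\cS^f$ and $\tilde\cS^f$ are multiples of $2^{-C}$, and the function $h(v)=-v\ln v$ is $C$-Lipschitz on such multiples in $[0,1]$. So, if $\tilde\Phi$ is defined like $\Phi$ but with $\tilde\cS^f$,
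\begin{equation}\label{eq:trunc}
|\Phi(p)-\tilde\Phi(p)|\le C^3/N^2\qquad(0\le p\le1).
\end{equation}

Now condition on all labels and on the bits outside $\set B$. Their joint distribution does not depend on $p$. For each string of coins, they determine whether the run queries $\set B$ and, if so, at which point it does so first. Let $\theta$ be the fraction of runs that query $\set B$, so that $\E\,\theta\le C/N$. For each output $z$,
\begin{equation}\label{eq:additive}
\tilde\cS^f(z)=v+\sum_{x\in\set B}a_x(b_x),
\end{equation}
where $v,a_x(0),a_x(1)$ are nonnegative multiples of $2^{-C}$ that depend on $z$ but not on the bits in $\set B$. Those bits are independent, each equal to one with probability $p$. Put $a=\sum_x[a_x(0)+a_x(1)]$. Then $v\le1$ and $a\le2$, and the sum of $a$ over all outputs is at most $2\theta$.

\medskip\noindent\textit{Step 3: extending to complex biases.}
For a fixed output $z$, the expectation over the bits in $\set B$,
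\[
\Psi(p)\defeq\E\,h\Big(v+\sum_xa_x(b_x)\Big)-h(v),
\]
is a polynomial in $p$. We claim that
\begin{equation}\label{eq:disc}
|\Psi(p)|\le(C+5)\,a\quad\text{for complex }p,\ |p-\tfrac12|\le\tfrac12 .
\end{equation}
Integration by parts and Frullani's formula give
\[
h(v)=\int_0^\infty\big[1-e^{-\lambda v}-v(1-e^{-\lambda})\big]\frac{d\lambda}{\lambda^2}.
\]
Expanding the expectation as a finite sum over the bits, we obtain $\Psi(p)=\int_0^\infty J(\lambda)\lambda^{-2}\,d\lambda$ for every complex $p$, where
\begin{align*}
J(\lambda)&=e^{-\lambda v}\big(1-\Pi(\lambda)\big)-\bar a\,(1-e^{-\lambda}),\\
\Pi(\lambda)&=\prod_x\big[(1-p)e^{-\lambda a_x(0)}+p\,e^{-\lambda a_x(1)}\big],\\
\bar a&=\sum_x\big[(1-p)a_x(0)+p\,a_x(1)\big].
\end{align*}

On the disc in~(\ref{eq:disc}), both $|p|$ and $|1-p|$ are at most one. The convex function $|(1-p)t_0+pt_1|$ is thus at most one at the corners of the square $[0,1]^2$, and hence on the whole square. Every factor of $\Pi$ therefore has modulus at most one. Also, $1-e^{-\lambda t}\le\min\{\lambda,2^C\}\,t$ for every nonnegative multiple $t$ of $2^{-C}$. Telescoping the product, and differentiating it in $\lambda$, we find
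\begin{gather*}
|1-\Pi|\le\min\{\lambda,2^C\}\,a,\\
|\Pi'|\le a,\qquad|\Pi''|\le a^2,\qquad|\bar a|\le a .
\end{gather*}
The range $\lambda\ge1$ thus contributes at most $(C\ln2+2)a$ to $|\Psi(p)|$. For $\lambda\le1$, note that $J(0)=J'(0)=0$ and
\[
|J''|\le v^2|1-\Pi|+2v|\Pi'|+|\Pi''|+|\bar a|\le6a .
\]
Hence $|J(\lambda)|\le3a\lambda^2$, and this range contributes at most $3a$. This proves~(\ref{eq:disc}).

Sum~(\ref{eq:disc}) over the outputs and remove the conditioning. Up to an additive constant, $\tilde\Phi$ is a polynomial whose modulus on the disc is at most $2C(C+5)/N\le12C^2/N$. By Cauchy's estimates, it differs on $[\frac14,\frac34]$ from its Taylor polynomial of degree $k$ about $\frac12$ by at most $12C^22^{-k}/N$. The measure $\nu_1-\nu_0$ annihilates that Taylor polynomial. Together with~(\ref{eq:trunc}), this proves~(\ref{eq:onestep}), hence~(\ref{eq:claim}) and the lower bound on $C$.

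\medskip\noindent\textit{Step 4: the oracle.}
The oracle encodes one function $f_n$ for each $n$. The two oracle circuits that sample~(\ref{eq:wf}) from $f_n$ form an instance $I_n$ of $\SD$. Its size lies between $n$ and $\poly(n)$, so
\[
\varepsilon_n\defeq\max\{\varepsilon(|I_n|),1/n\}=o(1/\log n).
\]
List all polynomial-time machines that output a pair of classical oracle circuits, each machine appearing infinitely often. For each in turn, choose a large $n$ for which $f_n$ is still undefined, and run the machine on $I_n$. Set to zero all undefined functions, other than $f_n$, that its two circuits could query. There are finitely many of these. The circuits are now samplers of cost $\poly(n)$ for $f_n$, whereas $c\,2^{c/\varepsilon_n}$ is superpolynomial. For $n$ large enough, they therefore fail Definition~\ref{def:test} on some $f_n$ with $|T_{f_n}-\frac12|\ge\varepsilon_n$. Fix this $f_n$ and continue.

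Relative to the resulting oracle, every candidate for an efficient classical entropic test fails on infinitely many instances of $\SD[\frac12+\varepsilon,\frac12-\varepsilon]$. By fact~(c), the problem is not in $\SZK$.\hfill$\square$

\medskip\section{Conclusions}

The probability of guessing a bit can be expressed, to any inverse-polynomial accuracy, as a polynomially bounded combination of entropies of efficiently preparable quantum states. Trace distance and fidelity can therefore be compared with a threshold in $\QSZK$ at every inverse-polynomial gap. Classical black-box reductions stop at a gap of order $1/\log n$. The proofs locate the difference in Eq.~(\ref{eq:additive}): a classical sampler adds up nonnegative probabilities, so its expected entropy depends analytically on the bias of the channel, whereas quantum amplitudes can cancel.

Theorem~\ref{th:classical} does not exclude a classical reduction that exploits the code of the circuits. We also leave open whether Theorem~\ref{th:main} extends to the guessing probability of three or more quantum states. By the completeness results of~\cite{HL}, an extension to polynomially many states would carry Corollary~\ref{cor:bit} over to provers that answer with logarithmically many bits.

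\end{document}
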